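\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Quadratic complexity lower bound along a subsequence\\ for all polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem*{mainthm}{Theorem 4}

\begin{document}

\maketitle

\begin{abstract}
We show by a short volume argument that the complexity function $P_n$ of every polygonal billiard satisfies $\limsup P_n/n^2>0$. This contains Scheglov's estimate $\limsup P_n/n^{\frac{2}{\sqrt3}-\epsilon}>0$ for typical right triangles.
\end{abstract}

\section{Overview}

Let $Q$ be a simple polygon in the plane. A billiard orbit in $Q$ which starts and ends at vertices, and meets no vertex in between, is called a generalized diagonal. The complexity function $P_n$ is the number of generalized diagonals with at most $n$ reflections. We count them without orientation and leave out the sides of $Q$; these conventions do not affect any statement below.

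The two classical results on the growth of $P_n$ are due to Katok \cite{Ka} and Masur \cite{M1}, \cite{M2}.

\begin{thm}[Katok, 1987]
In every polygon $P_n$ grows more slowly than any exponential.
\end{thm}

\begin{thm}[Masur, 1988, 1990]
If all angles of $Q$ are rational multiples of $\pi$, then for large $n$ the ratio $P_n/n^2$ stays between two positive constants.
\end{thm}

Estimating $P_n$ for irrational polygons is one of the problems on Katok's list \cite{Ka2}. From above, Scheglov \cite{S1} obtained $P_n<Ce^{n^\epsilon}$ for almost every triangle. From below, Troubetzkoy \cite{Tr} proved that the number of orbit codes of length $n$ is at least quadratic, which corresponds to linear growth of $P_n$. Hooper \cite{Ho} found open sets of polygons with growth at least $n\log^k n$. Krueger, Nogueira and Troubetzkoy \cite{KNT} showed that for a dense $G_\delta$ set of polygons $\log P_n/\log n$ tends to $2$ along a subsequence. For right triangles, Scheglov \cite{S2} proved the following.

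\begin{thm}[Scheglov, 2022]
For Lebesgue almost every right triangle and every $\epsilon>0$,
$\limsup P_n/n^{\frac{2}{\sqrt3}-\epsilon}>0$.
\end{thm}

His proof, the only one known to us, passes to a rhombus and combines a lemma on indexed partitions, Khinchin's theorem on continued fractions, and the construction and deformation of periodic orbits. The proof below needs none of these.

Informally, the idea is as follows. If a direction at a vertex is not too close to any short generalized diagonal, then a long thin rectangle can be laid out from the vertex in that direction. These rectangles overlap in the billiard table, but their lifts to the phase space do not. The phase space has finite volume, so such directions are few, and therefore generalized diagonals are many.

Several ingredients are borrowed. The proof that the lifts do not overlap imitates the proof of Minkowski's convex body theorem. On translation surfaces, area arguments of this kind are a standard source of short saddle connections; see Vorobets \cite[Proposition 3.1]{Vo}. Covering the circle of directions by arcs to bound a sum of reciprocal lengths is also known in that setting. We follow Dozier \cite[Lemmas 3.2 and 3.3]{Do}, who builds on Masur \cite{M1} and on Marchese, Trevi\~no and Weil \cite{MTW}. In arbitrary polygons, averaging was used by Boshernitzan and by Gutkin and Rams \cite{GR} to count orbits between typical points. What we add is to apply Minkowski's argument to all directions at once, in the three-dimensional phase space, where irrational angles cause no difficulty.

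This gives Theorem 3 with a larger exponent and with no condition on the polygon.

\begin{thm}
For every polygon, $\displaystyle\limsup_{n\to\infty}P_n/n^2>0$.
\end{thm}

\section{Development and the flat sphere}

Glue two copies of $Q$ along their boundaries. This gives a sphere $S$, which we orient. Its metric is flat on the complement $S^\circ$ of the vertices, and folding $S$ back onto $Q$ turns geodesics into billiard orbits. As usual, an orbit is \emph{developed} into a straight segment by reflecting the polygon instead of the orbit.

The phase space $M$ is the set of unit tangent vectors to $S^\circ$. In an oriented Euclidean chart such a vector is given by a point $x+iy$ and an angle $\omega$. Changes of chart are rigid motions, so the volume $dx\,dy\,d\omega$ is well defined on $M$. The total volume is
\[
V=2\pi\operatorname{area}(S)<\infty .
\]

Fix a vertex $v$, and let $\Theta$ be twice the angle of $Q$ at $v$. The directions on $S$ at $v$ form the circle $\mathbb R/\Theta\mathbb Z$, oriented counterclockwise. Let $g_\theta(t)$ be the unit speed geodesic leaving $v$ in the direction $\theta$, and let $\ell(\theta)\in(0,\infty]$ be the first positive time at which it meets a vertex. Put
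\[
N(L)=\#\{\theta:\ \ell(\theta)\le L\}.
\]
We need the standard comparison between geometric length and the number of reflections.

\begin{Lemma}\label{length}
There is an integer $K$ such that $N(n)\le 4P_{Kn}+2<\infty$ for all integers $n\ge1$.
\end{Lemma}

\begin{proof}
By compactness there is $\delta>0$ such that a set of diameter at most $\delta$ meets at most two sides of $Q$, and these are adjacent if there are two. Suppose a piece of orbit of length at most $\delta$ has $k\ge2$ reflections. They alternate between two sides which meet at some vertex, at an angle $\beta$. In the development this piece is a segment seen from that vertex under an angle at least $(k-1)\beta$, so $k\le1+\pi/\beta$. Hence, for a suitable $K$, an orbit of geometric length at most $n$ has at most $Kn$ reflections.

Apart from the two directions along the sides, each $\theta$ with $\ell(\theta)\le n$ therefore gives a diagonal counted by $P_{Kn}$. A diagonal has two ends and $S$ has two sheets, so it arises from at most four directions. Finally, $P_{Kn}$ is finite because a diagonal is determined by its end vertices and the sequence of sides it hits.
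\end{proof}

\section{Free directions}

Fix numbers $0<\mu\le T$. Call a direction $\theta$ \emph{free} if
\[
\operatorname{dist}(\theta,\varphi)>\frac{\pi\mu}{2\ell(\varphi)}
\qquad\text{for every $\varphi$ with }\ell(\varphi)\le 2T .
\]
The set $G$ of free directions is the complement of finitely many closed arcs. It is therefore open, and its measure satisfies
\begin{equation}\label{arcs}
|G|\ \ge\ \Theta-\pi\mu\sum_{\ell(\varphi)\le2T}\frac1{\ell(\varphi)} .
\end{equation}

In a free direction one can lay out on $S$ the rectangle
\[
D=\{x+iy:\ 0\le x\le T,\ |y|\le\mu\},
\]
with $0$ placed at $v$. The image is allowed to overlap itself and to wind around $v$.

\begin{Lemma}\label{rect}
If $\theta$ is free, then the formula
\[
E_\theta(re^{i\psi})=g_{\theta+\psi}(r),\qquad |\psi|\le\pi/2,
\]
defines an orientation preserving local isometry $E_\theta:D\setminus\{0\}\to S^\circ$.
\end{Lemma}

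\begin{proof}
Let $re^{i\psi}\in D\setminus\{0\}$. Then $r\le2T$ and
\[
|\psi|\le\frac\pi2|\sin\psi|\le\frac{\pi\mu}{2r}.
\]
If $\ell(\theta+\psi)\le r$, the direction $\varphi=\theta+\psi$ would violate the freeness of $\theta$. So $g_{\theta+\psi}$ meets no vertex in the time interval $(0,r]$. A thin enough sector around this geodesic, of radius slightly more than $r$, then develops onto a plane sector in which $r$ and $\psi$ are polar coordinates. This proves the claim near $re^{i\psi}$.
\end{proof}

\section{Rectangle map and the main estimate}

Let $B=\{x+iy:\ 0<x<T,\ 0<y<\mu\}\subset D$. Define the \emph{rectangle map}
\[
F:G\times B\longrightarrow M
\]
by letting $F(\theta,z)$ be the image under $E_\theta$ of the horizontal unit vector $1$ based at $z$.

\begin{Lemma}\label{pack}
The map $F$ is injective and preserves volume. Consequently $|G|\,T\mu\le V$.
\end{Lemma}

\begin{proof}
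Near a point $(\theta_0,z_0)$ we have $E_\theta(z)=E_{\theta_0}(e^{i(\theta-\theta_0)}z)$. So in the chart of $S^\circ$ given by $E_{\theta_0}$ near $z_0$, the vector $F(\theta,z)$ has base point $e^{i(\theta-\theta_0)}z$ and angle $\theta-\theta_0$. Thus $F$ is a local diffeomorphism whose Jacobian has absolute value $1$.

Suppose that $F(\theta_1,z_1)=F(\theta_2,z_2)$, numbered so that $\operatorname{Re}z_1\le\operatorname{Re}z_2$. For $0\le t\le1$ the point $z_2-tz_1$ lies in $D$, and it is nonzero for $t<1$. By Lemma \ref{rect}, the two paths
\[
\sigma_1(t)=E_{\theta_1}(z_1-tz_1),\qquad
\sigma_2(t)=E_{\theta_2}(z_2-tz_1),\qquad 0\le t<1,
\]
are geodesics in $S^\circ$ starting at the same point. The differentials of $E_{\theta_1}$ at $z_1$ and of $E_{\theta_2}$ at $z_2$ are orientation preserving isometries which agree on the vector $1$, so they are equal. Hence the two geodesics also have the same initial velocity, and $\sigma_1=\sigma_2$.

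Now let $t\to1$. Then $\sigma_1(t)$ tends to the vertex $v$. If $z_2\ne z_1$, then $\sigma_2(t)$ tends to $E_{\theta_2}(z_2-z_1)$, which by Lemma \ref{rect} is not a vertex. So $z_1=z_2$. The equality $\sigma_1=\sigma_2$ now says that the geodesics leaving $v$ in the directions $\theta_1+\arg z_1$ and $\theta_2+\arg z_1$ share an initial segment. Hence $\theta_1=\theta_2$.
\end{proof}

\begin{mainthm}
For every polygon, $\displaystyle\limsup_{n\to\infty}P_n/n^2>0$.
\end{mainthm}

\begin{proof}
Take $\mu=2V/(\Theta T)$, with $T$ so large that $\mu\le T$. Lemma \ref{pack} gives $|G|\le\Theta/2$. Substituting this in \eqref{arcs} and writing $L=2T$, we get
\begin{equation}\label{sum}
\sum_{\ell(\varphi)\le L}\frac1{\ell(\varphi)}\ \ge\ \frac{\Theta}{2\pi\mu}\ =\ \frac{\Theta^2}{8\pi V}\,L
\qquad\text{for all large }L .
\end{equation}

Suppose that $P_n=o(n^2)$. Then $N(L)=o(L^2)$ by Lemma \ref{length}. Since $N$ vanishes near $0$, partial summation gives
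\[
\sum_{\ell(\varphi)\le L}\frac1{\ell(\varphi)}=\frac{N(L)}{L}+\int_0^L\frac{N(t)}{t^2}\,dt=o(L),
\]
which contradicts \eqref{sum}.
\end{proof}

Since $\frac2{\sqrt3}-\epsilon<2$, Theorem 3 follows. It holds for every right triangle, and the upper limit in it is infinite.

\medskip
\noindent\textbf{Remark.} By Theorem 2, the exponent $2$ cannot be raised in a statement about all polygons. Like Theorem 3, our result concerns a subsequence of $n$; we do not prove that $\liminf P_n/n^2>0$.

\end{document}
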